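\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}[theorem]{Main Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{subsec}[theorem]{}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{construction}[theorem]{Construction}

\newcommand{\A}{\mathbf{A}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Aff}{\mathrm{Aff}}
\newcommand{\ssu}{^{\mathrm{ssu}}}
\newcommand{\scu}{^{\mathrm{scu}}}
\newcommand{\sU}{\mathcal{U}}
\newcommand{\sW}{\mathcal{W}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
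\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fq}{\mathfrak{q}}

\begin{document}

\title{Manin and Runge obstructions to strong approximation\\ at infinity for homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a homogeneous space, with connected stabilizer, of a connected algebraic group over a number field. Borovoi and Demarche showed that the adelic points of $X$ with no Manin obstruction can be approximated by rational points away from a suitable finite set $S$ of places. We strengthen their theorem by approximating at the places of $S$ as well, where the targets are points at infinity in an arbitrary equivariant compactification. If the group is linear, $X$ has only constant invertible functions, and the stabilizer has nontrivial image in every simple quotient, we determine exactly which targets are limits of generic sequences of rational points. The Manin obstruction and an obstruction of Runge type are the only ones. The proof uses Ratner's theorem and the subspace theorem.
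\end{abstract}

\setcounter{section}{-1}

\section{Introduction}

Throughout, $k$ is a number field with ring of ad\`eles $\A$ and set of archimedean places $\Omega_\infty$. For a finite set $S$ of places we write $\A=\A^S\times k_S$, where $k_S=\prod_{v\in S}k_v$, and we put $k_\infty=k_{\Omega_\infty}$. For a smooth $k$-variety $X$, let $X(\A)^{\Br}$ be the set of adelic points orthogonal to $\Br(X)$ under the Manin pairing. It is closed and contains $X(k)$.

Let $X=H\backslash G$ with $G$ and $H$ connected. Under a noncompactness assumption at $S\supset\Omega_\infty$ and a finiteness assumption on a Tate--Shafarevich group, Borovoi and Demarche \cite{BD} proved that every point of $X(\A)^{\Br}$ is a limit of rational points in $X(\A^S)$. At the places of $S$ their theorem only puts the approximating points near a given orbit. Something must be given up there: if $X$ is affine, then $X(k)$ is discrete in $X(\A)$, so the approximating points go to infinity in $X(k_S)$. We ask in which directions they can go. That is, given an equivariant compactification $Z$ of $X$, which points of $X(\A^S)\times Z(k_S)$ are limits of points of $X(k)$?

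Besides the Brauer group there is a second obstruction, which goes back to Runge's method. Suppose that $G$ is linear and $\bar k[X]^*=\bar k^*$, and for the moment that $k=\Q$. Let $(x_n)$ be a sequence in $X(\A)$ which is bounded away from $S$. We call it \emph{escaping} if
\[
\prod_{v\in S}\|\varphi(x_{n,v})\|_v\longrightarrow\infty
\]
for every nonconstant equivariant morphism $\varphi$ from $X$ to a representation of $G$. We call a sequence in $X(\Q)$ \emph{generic} if each proper closed subset of $X$ contains only finitely many of its terms. By Northcott's theorem, a generic sequence which is bounded away from $S$ is escaping. For general $k$ we apply both definitions to the Weil restriction $R_{k/\Q}X$.

\begin{theorem}\label{thm:iff}
Let $G$ be a connected linear $k$-group and $X=H\backslash G$, where $H$ is connected and $\bar k[X]^*=\bar k^*$. Assume that $H$ has nontrivial image in every $k$-simple adjoint quotient of $G$. Let $Z$ be any quasi-projective $G$-variety containing $X$ as an open orbit, and let $S\supset\Omega_\infty$ be any finite set of places. For $z\in X(\A^S)\times Z(k_S)$ the following are equivalent:

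{\rm (a)} $z$ is the limit of a generic sequence of points of $X(k)$;

{\rm (b)} $z$ is the limit of an escaping sequence of points of $X(\A)^{\Br}$.
\end{theorem}

The groups $G$ and $H$ need not be reductive, $H$ may have characters, and $Z$ may be singular. At each place of $S$, archimedean or not, $z_v$ may be a point of $X$ or any point of the boundary. Corollary~\ref{cor:disc} treats nonconnected stabilizers. When the boundary is a homogeneous divisor, the criterion is explicit and the two extra assumptions are not needed.

\begin{theorem}\label{thm:div}
Let $G$ be a connected linear $\Q$-group. Let $Z$ be a smooth quasi-projective $G$-variety with two geometric orbits, an open one $X=H\backslash G$ with $H$ connected, and a divisor $D$. Let $v$ be any place of $\Q$. A point $z\in X(\A^{\{v\}})\times D(\Q_v)$ is the limit of a generic sequence of points of $X(\Q)$ if and only if $\Q[Z]=\Q$ and $z$ lies in the closure of $X(\A)^{\Br}$.
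\end{theorem}

Both results follow from Main Theorem~\ref{thm:main}, which holds for all connected groups, linear or not, and contains the approximation theorem of \cite{BD}. We are unable to remove the assumption on simple quotients from Theorem~\ref{thm:iff}. Without it, the statement would imply that all real algebraic numbers of degree at least $3$ have unbounded partial quotients (Remark~\ref{rem:cf}).

The theorem of \cite{BD} has been extended to arbitrary stabilizers by Demeio \cite{D}, to varieties with an open orbit by Cao \cite{C}, and in many cases to complements of subsets of codimension two by Cao, Liang and Xu \cite{CLX}. These results do not prescribe a direction at infinity. Wilsch \cite{W} found the obstruction given by a function which is regular along a boundary stratum. The closest result to ours is due to Santens \cite[Theorem 1.3]{Sa}: for smooth toric varieties with only constant invertible functions, this obstruction and Manin's are the only ones to approximating boundary strata at the archimedean places. For homogeneous spaces one function is not enough, see Counter-example~\ref{ex}. On the side of counting, Gorodnik, Oh and Shah \cite{GOS} described the distribution of integral points of symmetric varieties along the real Satake boundary. Zhang \cite{Z} used equivariant compactifications and unipotent flows to count integral points for suitable heights or large stabilizers.

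We use \cite{BD} to reduce to one orbit of a simply connected group $N$. We then construct an algebraic arc in $N$ which runs towards the target, and show that pieces of it equidistribute in $N(\Q)\backslash N(\A)$. The use of unipotent flows for integral points goes back to Eskin, Mozes and Shah \cite{EMS}; for rational points see also the recent preprint \cite{M}. Our equidistribution argument follows Dani and Margulis \cite{DM} and Shah \cite{Sh}. Real arcs which contract no vector were treated by Bersudsky, Shah and Xing \cite{BSX}. Our arcs may contract irrational vectors. We handle this with the subspace theorem and the Harder--Narasimhan formalism of Faltings and W\"ustholz \cite{FW}, which Breuillard and de Saxc\'e \cite{BS} have already combined with nondivergence estimates. The idea of expanding by a cocharacter of $H$ appears in the work of Shah and Weiss \cite{SW}.

\section{Main results}

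\begin{subsec}\label{ss:groups}
Let $G$ be a connected algebraic $k$-group, $H$ a connected subgroup, and $X=H\backslash G$. As in \cite{BD}, $G^{\rm abvar}$ is the largest abelian variety quotient of $G$, and $G\ssu$ is the kernel of the map onto the largest semiabelian quotient. Let $N=G\scu$ be the universal covering of $G\ssu$. It is an extension of a semisimple simply connected group $G^{\rm sc}$ by a unipotent group; we call any such extension \emph{simply connected}. The group $G$ acts on $N$ by conjugation. The $N$-orbits in $X$ are the fibres of
\[
\psi\colon X\to Y:=G/HG\ssu .
\]
If $G$ is linear, then $Y$ is a point if and only if $\bar k[X]^*=\bar k^*$.

Put $\Br_1(X,G)=\ker[\Br(X)\to\Br(G_{\bar k})]$. Suppose that the Tate--Shafarevich group of $G^{\rm abvar}$ is finite, that $S\supset\Omega_\infty$, and that $G^{\rm sc}(k)$ is dense in $G^{\rm sc}(\A^S)$. Then \cite[Main Theorem 1.4]{BD} states that
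\begin{equation}\label{eq:BD}
X(\A)^{\Br_1(X,G)}=\overline{X(k)\,N(k_S)\,G(k_\infty)^0},
\end{equation}
where $(\ )^0$ denotes the identity component.
\end{subsec}

\begin{subsec}\label{ss:esc}
All actions, including the adjoint action, are written on the right. Gothic letters denote Lie algebras, and bounded means relatively compact. Suppose first that $k=\Q$.

A \emph{test map} is an equivariant $Y$-morphism $\varphi$ from $X$ to a $G$-equivariant vector bundle over $Y$ which is not constant on the fibres of $\psi$. It vanishes nowhere. We fix continuous norms on the bundle at each place. Let $(x_n)$ be a sequence in $X(\A)$ whose images in $X(\A^S)$ and $Y(\A)$ are bounded. It is \emph{escaping} if $\prod_{v\in S}\|\varphi(x_{n,v})\|_v\to\infty$ for every test map $\varphi$.

A \emph{free quotient} is a surjection $\theta\colon G\to Q$ onto a $\Q$-simple adjoint group such that $\theta(H)=1$. It induces a map $\theta\colon X\to Q$. The sequence $(x_n)$ is \emph{wide} if, for every free quotient and every choice of bases $(e_{v,i})_i$ of $\fq\otimes\Q_v$ for $v\in S$,
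\[
\prod_{v\in S}\prod_i\|e_{v,i}\,\theta(x_{n,v})\|_v\longrightarrow\infty .
\]
This excludes subsequences along which $\theta(x_n)$ stays at bounded distance from a fixed group of diagonal matrices. If there is no free quotient, every sequence is wide.

Neither notion changes if we enlarge $S$, change the base point of $X$, or multiply $(x_n)$ by a bounded sequence in $G(\A)$. For general $k$ we apply both definitions to $R_{k/\Q}X$ and the set of places of $\Q$ below $S$.
\end{subsec}

\begin{maintheorem}\label{thm:main}
Let $G$ be a connected algebraic $k$-group such that $G^{\rm abvar}$ has finite Tate--Shafarevich group, and let $X=H\backslash G$ with $H$ connected. Let $C\subset G$ be a connected subgroup acting transitively on $Y$. Let $S\supset\Omega_\infty$ be finite, and let $j\colon X\to Z$ be an equivariant morphism to a quasi-projective $G$-variety.

Let $x\in X(\A)$ be orthogonal to $\Br_1(X,G)$. Let $g_n\in N(k_S)$ be such that $(xg_n)$ is escaping and wide, and $j(x_Sg_n)$ converges to a point $y\in Z(k_S)$. Then for all open neighbourhoods $\sU\subset X(\A)$ of $x$ and $\sW\subset Z(k_S)$ of $y$ there exist $x'\in X(k)$ and $c\in C(k_\infty)^0$ such that
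\[
x'c\in\sU\,N(k_S)\qquad\text{and}\qquad j(x'c)\in\sW .
\]
\end{maintheorem}

If $Y$ is a point we take $C=1$. In general $c$ cannot be omitted, as $X=\mathbb{G}_m$ shows, and we do not consider directions at infinity in $Y$ itself.

\begin{proposition}\label{prop:BD}
If $S\supset\Omega_\infty$ and $G^{\rm sc}(k)$ is dense in $G^{\rm sc}(\A^S)$, then for every $x\in X(\A)$ there exist $g_n\in N(k_S)$ such that $(xg_n)$ is escaping and wide.
\end{proposition}

Thus the inclusion $\subset$ of \eqref{eq:BD} is the case of Main Theorem~\ref{thm:main} in which $Z$ is a point and $C=G$.

\begin{subsec}\label{ex}
\emph{Counter-example with one function instead of several.}
There are countably many maps $\varphi$. So condition (b) of Theorem~\ref{thm:iff} fails exactly when the part of $X(\A)^{\Br}$ near $z$ is covered by finitely many sets, on each of which some $\prod_{v\in S}\|\varphi\|_v$ is bounded. We show that one set is not always enough.

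Let $G=X=\Ga^4$ over $\Q$. Glue $X$ to an affine space with coordinates $t_1,t_2,u_1,u_2$ along $\{x_3x_4\ne0\}=\{t_1t_2\ne0\}$ by
\[
x_1=u_1+\frac{t_1}{t_2},\qquad x_2=u_2+\frac{t_2}{t_1},\qquad
x_3=\frac1{t_1t_2},\qquad x_4=\frac1{t_1t_2^2}.
\]
The result $Z$ is a $\Ga^2$-torsor over a smooth toric surface, so it is smooth and quasi-projective. A translation of $X$ multiplies each $t_i$ by a function congruent to $1$ modulo $t_1t_2$. Hence it changes each $u_i$ by a function regular along $t_1t_2=0$, and the action of $G$ extends to $Z$.

The ring $\Q[Z]$ is stable under the $\partial/\partial x_i$. It contains no polynomial of degree one, because the polar parts of the $x_i$ are linearly independent. So $\Q[Z]=\Q$, and the obstruction of \cite{W,Sa} vanishes along $t_1=t_2=0$. Also $\Br(X)=\Br(\Q)$. Nevertheless $\min(|x_1|,|x_2|)$ is bounded near any real point with $t_1=t_2=0$. The points of $\Z^4$ near such a point therefore lie on finitely many hyperplanes.
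\end{subsec}

\begin{remark}\label{rem:cf}
Here is the difficulty with sequences that are not wide. Let $G=X=\SL_2$ over $\Q$, $S=\{\infty\}$ and $x=1$. Let $\alpha$ be real algebraic of degree at least $3$. For $g$ with rows $r_1,r_2$ put
\[
j(g)=(r_1-\alpha r_2)\otimes r_2\in R_{\Q(\alpha)/\Q}\mathbb{A}^4\subset Z=R_{\Q(\alpha)/\Q}\mathbb{P}^4 .
\]
Let $g_n$ have rows $(1/n,\alpha n)$ and $(0,n)$. A nonzero rational binary form of degree $d$ vanishes at $\alpha$ to order at most $d/3$. Hence $\|wg_n\|\gg n^{d/3}$ for each nonzero $w\in\mathrm{Sym}^d\Q^2$, and $(g_n)$ is escaping. At the given real place of $\Q(\alpha)$ we have $j(g_n)=e_1\otimes e_2$. The conclusion of the main theorem, for a convergent subsequence, would give integer matrices $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ with $(a-\alpha c)d\to1$ and $(b-\alpha d)d\to0$. So $\alpha$ would have unbounded partial quotients. This is not known for any such $\alpha$, see \cite[Conjecture 1.2]{DV}. The same applies to Theorem~\ref{thm:iff}, with an equivariant compactification of $X$ to which $j$ extends.
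\end{remark}

\section{Families of arcs}

In Sections 2--4 the ground field is $\Q$, the set $S$ contains $\infty$, and $N$ is simply connected. We write $N_S=N(\Q_S)$. Representations, their subspaces, and subgroups are defined over $\Q$. Each representation $V$ comes with a basis. It gives a lattice, the Euclidean norm at $\infty$, and the maximum norms at finite places. For $w\in V\otimes\Q_S$ put $\|w\|=\prod_{v\in S}\|w_v\|_v$; this is invariant under $S$-units. For a subspace $V'$, we denote by $\det V'$ a generator of its top exterior power.

\begin{subsec}\label{ss:fam}
Let $E_v$ be the algebraic closure of $\Q$ in $\Q_v$. Let $\mathcal{R}_v$ be the ring of convergent power series in $b=(b_1,\dots,b_m)$ and $t$ with coefficients in $E_v$. A \emph{family} is a tuple $g=(g_v)_{v\in S}$ with $g_v\in N(\mathcal{R}_v[1/t])$. It is an \emph{arc} if $m=0$. For small parameters $(b,t)=(b_v,t_v)_{v\in S}$ with all $t_v\ne0$ it takes a value $g(b,t)\in N_S\subset N(\A)$.

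Let $V$ be a representation of $N$. For $w\in V\otimes E_v$ put $\nu_v(w)=\mathrm{ord}_t(wg_v)$, and for $w\in V$ put $\nu(w)=\sum_v\nu_v(w)$. The spaces $F_v^i=\{\nu_v\ge i\}$ filter $V\otimes E_v$. For a subspace $V'\subset V$ set
\[
\deg_vV'=\max\sum_i\nu_v(e_i),\qquad \deg V'=\sum_{v\in S}\deg_vV',
\]
the maximum being over the bases $(e_i)$ of $V'\otimes E_v$. It is attained at the bases adapted to the induced filtration. So $\deg_vV'=i_0\dim V'+\sum_{i>i_0}\dim((V'\otimes E_v)\cap F^i_v)$ for $i_0\ll0$. These two descriptions give
\begin{align}
\nu(\det V')&\ge\deg V',\label{eq:det}\\
\deg(V'+V'')+\deg(V'\cap V'')&\ge\deg V'+\deg V''.\label{eq:super}
\end{align}

We say that $g$ is \emph{expanding on} $V$ if $\deg V'<0$ for every subspace $V'\not\subset V^N$. We say that $g_v$ is \emph{logarithmic modulo} an ideal $\fm\subset\fn$ if $t\,g_v^{-1}\partial g_v/\partial t$ and all the $g_v^{-1}\partial g_v/\partial b_l$ have no pole along $t=0$ modulo $\fm$.
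\end{subsec}

\begin{lemma}\label{lem:spec}
Given a family $g$ and a representation $V$, there is an arc $\tilde g(t)=g(\beta(t),t^e)$, with $\beta$ polynomial and $\beta(0)=0$, such that every inequality $\deg V'<0$ or $\deg_vV'<0$ which holds for $g$ also holds for $\tilde g$.
\end{lemma}

\begin{proof}
The coefficient of $t^i$ in $wg_v$ embeds $F_v^i/F_v^{i+1}$ in the space of vector-valued power series in $b$. Choose $D\ge2$ such that all these maps stay injective modulo terms of degree $\ge D$. Put $\beta_l(t)=t^{D^{m+1}+D^{l-1}}$ and $d=D^{m+2}$. The monomials in $b$ of degree $<D$ go to distinct powers of $t$ with exponent $<d$. The other monomials go to powers with exponent $\ge d$. So for $e\ge d$ we have $\mathrm{ord}_t(w\tilde g_v)\le e\nu_v(w)+d$ for all $w$. Take $e>d\,|S|\dim V$.
\end{proof}

\begin{lemma}\label{lem:log}
Let $V$ be a representation of $N$, and let $\fm$ be the kernel of $\fn\to\mathrm{End}(V)$. Then $\deg_vV\le0$, with equality if and only if $g_v$ is logarithmic modulo $\fm$.
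\end{lemma}

\begin{proof}
In an adapted basis $(e_i)$ the matrix of $g_v$ is $\mathrm{diag}(t^{\nu_v(e_i)})\,\kappa$, where $\kappa$ has entries in $\mathcal{R}_v$. Since $N$ has no characters, $\det\kappa=t^{-\deg_vV}$. So $\deg_vV\le0$. In case of equality $\kappa$ is invertible over $\mathcal{R}_v$, and differentiation shows that $g_v$ is logarithmic.

For the converse we may assume that $g$ is an arc, since the substitution of Lemma~\ref{lem:spec} preserves being logarithmic. Then $t\,(wg_v)'=wg_v\,\Lambda(t)$, where $\Lambda$ has no pole. So the leading coefficient $f_i$ of $e_ig_v$ is an eigenvector of $\Lambda(0)$ with eigenvalue $\nu_v(e_i)$. The $f_i$ with a given eigenvalue are independent, because the basis is adapted. Hence all the $f_i$ are independent. Thus $\det\kappa(0)\ne0$ and $\deg_vV=0$.
\end{proof}

The next lemma is the usual source of unipotent invariance, cf.\ \cite{Sh,BSX}.

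\begin{lemma}\label{lem:unip}
Let $g_v$ be an arc with $g_v^{-1}g_v'=t^{-e}(\xi+O(t))$, where $e\ge2$. Then $\xi$ is nilpotent, and $g_v(t)^{-1}g_v(t+rt^e)\to\exp(r\xi)$ as $t\to0$, uniformly for bounded $r\in\Q_v$.
\end{lemma}

\begin{proof}
In a faithful representation, $\Phi=g_v(t)^{-1}g_v(t+rt^e)$ is a power of $t$ times a convergent series in $t$ and $rt^{e-1}$. So $\Phi=\sum_{i\ge i_0}\Phi_i(r)t^i$ with polynomials $\Phi_i$ and $\Phi_{i_0}\ne0$. We have $\Phi|_{r=0}=1$ and $\partial\Phi/\partial r=\Phi\,(\xi+O(t))$. Hence $\Phi_{i_0}(r)=\Phi_{i_0}(0)\exp(r\xi)$ as formal series. This forces $i_0=0$ and $\Phi_0=\exp(r\xi)$. Since $\Phi_0$ is a polynomial, $\xi$ is nilpotent.
\end{proof}

\section{Equidistribution}

\begin{subsec}\label{ss:tools}
We give $\Q_S$ the maximum metric and a Haar measure $|\cdot|$, which is doubling. Let $B(s,\rho)$ denote an open ball, and put $B=B(0,1)$. A function $f\ge0$ is \emph{good} on a ball, with constants $C_0,\alpha>0$, if
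\[
|\{s\in B':f(s)<\epsilon\sup\nolimits_{B'}f\}|\le C_0\epsilon^\alpha|B'|
\]
for every smaller ball $B'$ and every $\epsilon>0$. If the $P_v$ are vector-valued polynomials of bounded degree, then $\prod_v\|P_v(s_v)\|_v$ is good with uniform constants. This follows from Lagrange interpolation in each factor. Goodness passes to maxima, and to functions within a factor $2$ of a good function.

We shall use three theorems.

\smallskip\noindent\emph{The subspace theorem} (Schmidt, Schlickewei; see \cite[\S7.2]{BG}). Let $m\ge2$ and $\epsilon>0$. For $v\in S$ let $\ell_{v,1},\dots,\ell_{v,m}$ be independent linear forms in $m$ variables over $E_v$. Then the $w\in\Z^m$ with $\prod_{v,i}|\ell_{v,i}(w)|_v\le\|w\|_\infty^{-\epsilon}$ lie in finitely many proper subspaces of $\Q^m$.

\smallskip\noindent\emph{Nondivergence} (Kleinbock and Tomanov \cite{KT}, with Mahler's criterion). Let $h\colon B(0,3^m)\to\SL_m(\Q_S)$ be continuous. Suppose that for every primitive decomposable $w\in\bigwedge\Z^m$ the function $\|wh(s)\|$ is good with constants $C_0,\alpha$ and has supremum at least $1$ on $B$. Then for each $\epsilon>0$ there is a compact subset of $\SL_m(\Z_S)\backslash\SL_m(\Q_S)$, independent of $h$, which contains the class of $h(s)$ for all $s\in B$ outside a set of measure $\epsilon$. Here $\Z_S$ is the ring of $S$-integers.

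\smallskip\noindent\emph{Measure classification} (Ratner \cite{R}, Margulis and Tomanov \cite{MT}, in the form \cite[Theorem 2]{T}). Let $\Gamma\subset N_S$ be an $S$-arithmetic lattice and $U\subset N(\Q_v)$ a one-parameter unipotent subgroup. Every ergodic $U$-invariant probability measure on $\Gamma\backslash N_S$ is the $h^{-1}L'h$-invariant measure on a closed set $\Gamma L'h$. Here $L'$ has finite index in $L_S$ for a connected $\Q$-subgroup $L$, and $U\subset h^{-1}L'h$.
\end{subsec}

For a linear group $L$, let $\Aff(L)=\Q\oplus\mathrm{Hom}(L,\Ga)$ be the representation in which $\Q$ is fixed and $g\in L$ sends a homomorphism $f$ to $f+f(g)$.

\begin{theorem}\label{thm:equi}
Suppose that $S$ contains a prime $q$ such that the semisimple quotient of $N$ splits over $\Q_q$. Let $V$ be a representation containing $\bigwedge\fn$, $\Aff(N)$ and $\bigwedge V_1$, where $V_1$ has finite kernel. Let $g$ be a family which is expanding on $V$. Then for every nonempty open $\mathcal{O}\subset N(\A)$ there are arbitrarily small $(b,t)$ with $g(b,t)\in N(\Q)\mathcal{O}$.
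\end{theorem}

The proof occupies the rest of this section. By Lemma~\ref{lem:spec} we may assume that $g$ is an arc. Let $0<\varepsilon<1$. Choose $t_{n,v},\eta_{n,v}\in\Q_v$ with $|t_{n,v}|_v\asymp n^{-1}$ and $|\eta_{n,v}|_v\asymp n^{-\varepsilon}$, and put
\[
c_n(s)=\bigl(g_v(t_{n,v}(1+\eta_{n,v}s_v))\bigr)_{v\in S}\in N_S .
\]
On any bounded subset of $\Q_S$ this is defined for large $n$.

\begin{lemma}\label{lem:growth}
If $\varepsilon$ is small enough, the following hold.

{\rm (i)} $\sup_{s\in B}\|wc_n(s)\|\to\infty$, uniformly over the primitive lattice vectors $w\in V\smallsetminus V^N$.

{\rm (ii)} In $\mathrm{End}(V\otimes\Q_v)$ we have $c_{n,v}(s)^{-1}P_{n,v}(s_v)\to1$, uniformly for bounded $s$, where $P_{n,v}$ is a Taylor polynomial of $c_{n,v}$ of fixed degree.
\end{lemma}

\begin{proof}
For each $v$ fix an adapted basis $(e_i)$ of $V\otimes E_v$ and put $\nu_i=\nu_v(e_i)$. For $w=\sum w_ie_i$ put $\|w\|_{n,v}=\max_i|w_i|_v\,n^{-\nu_i}$. Let $\kappa=1/(2\dim V)$. We claim that for large $n$
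\begin{equation}\label{eq:ST}
\prod_{v\in S}\|w\|_{n,v}\ge n^\kappa\qquad\text{for all primitive }w\notin V^N .
\end{equation}
Suppose that $w^{(n)}$ violates this for infinitely many $n$. Let $V'$ be a subspace of minimal dimension containing $w^{(n)}$ for infinitely many $n$, and keep only these $n$. Then $V'\not\subset V^N$, so $\deg V'\le-1$.

Let $\ell_{v,i}$ be the coordinate forms of an adapted basis of $V'\otimes E_v$. A form $\ell$ dual to a basis vector of order $a$ extends to a form on $V\otimes E_v$ which vanishes on $F_v^{a+1}$. So $|\ell(w)|_v\ll n^a\|w\|_{n,v}$ on $V'$. Hence
\[
\prod_{v,i}|\ell_{v,i}(w^{(n)})|_v\ll n^{\deg V'+\kappa\dim V'}\le n^{-1/2}.
\]
This is impossible if $\dim V'=1$, since the left side is then a nonzero constant. Otherwise note that $\|w^{(n)}\|_\infty=\|w^{(n)}\|\le n^{O(1)}$. The subspace theorem puts the $w^{(n)}$ in finitely many proper subspaces of $V'$, against minimality. This proves \eqref{eq:ST}.

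The functions $\phi_i(t,\sigma)=t^{-\nu_i}e_ig_v(t(1+\sigma))$ are analytic near $(0,0)$. We have $\phi_i(0,\sigma)=(1+\sigma)^{\nu_i}f_i$, where $f_i$ is the leading coefficient of $e_ig_v$. The $f_i$ with a given $\nu_i$ are independent, so these functions of $\sigma$ are independent. Thus for some $d$ the $d$-jets of the $\phi_i(t,\cdot)$ at $\sigma=0$ are independent, uniformly for small $t$. Taylor's formula now gives
\[
\sup_{s\in B}\|wc_{n,v}(s)\|_v\gg n^{-\varepsilon d}\|w\|_{n,v}.
\]
With \eqref{eq:ST} this proves (i) when $\varepsilon d|S|<\kappa$.

If $g_v$ and $g_v^{-1}$ have poles of order at most $a$ on $V$, then the Taylor polynomial of degree $D$ satisfies $c_{n,v}^{-1}P_{n,v}=1+O(n^{2a-\varepsilon(D+1)})$. This proves (ii).
\end{proof}

\begin{subsec}\label{ss:limit}
\emph{The limit measure.}
Let $K\subset N(\A^S)$ be a compact open subgroup, so small that $\Gamma=N(\Q)\cap K$ preserves the $S$-integral vectors of $V$ and $V_1$. By strong approximation \cite[Theorem 7.12]{PR} we have $N(\Q)\backslash N(\A)/K=\Gamma\backslash N_S$. Let $\mu_n$ be the image in $\Gamma\backslash N_S$ of the normalized measure on $B$ under $c_n$.

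By Lemma~\ref{lem:growth} the nondivergence theorem applies to $c_n$ acting on $V_1$. The map from $\Gamma\backslash N_S$ to the space of lattices in $V_1\otimes\Q_S$ is proper, because $V_1$ has finite kernel and $\Gamma$ is a lattice \cite[Theorem 1.13]{Rag}. So, after passing to a subsequence, $\mu_n$ tends to a probability measure $\mu$. Since $K$ is arbitrarily small, it suffices to show that $\mu$ is $N_S$-invariant.

Let $M$ be a connected normal subgroup of $N$ of maximal dimension such that $M_S$ preserves $\mu$. Suppose that $M\ne N$. Both $M$ and $\bar N=N/M$ are simply connected, and $N_S\to\bar N_S$ is onto. We denote images modulo $M$ by a bar; $\bar\Gamma$ is an $S$-arithmetic lattice. Exterior multiplication by $\det\fm$ embeds $\bigwedge\bar\fn$ in $V$.

At least one of the subrepresentations $\bar\fn$ and $\Aff(\bar N)$ of $V$ is nontrivial, and so has negative degree. By Lemma~\ref{lem:log} there is a place $v$ such that $g_v$ is not logarithmic modulo $\fm$. Lemma~\ref{lem:unip}, applied to $\bar g_v$, gives $e\ge2$ and a nilpotent $\xi\ne0$ in $\bar\fn\otimes\Q_v$. For $r\in\Q_v$ put $\delta_n=rt_{n,v}^{e-1}/\eta_{n,v}\in\Q_v$. Then $\delta_n\to0$ and
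\[
\bar c_n(s)^{-1}\bar c_n(s+\delta_n)\to\exp(r\xi)
\]
uniformly on $B$. So $\bar\mu$ is invariant under $U=\exp(\Q_v\xi)$.

Let $M_1\ne1$ be the smallest connected normal subgroup of $\bar N$ whose $\Q_v$-points contain $U$. For a connected subgroup $L\subset\bar N$ put
\[
\mathcal{X}(L)=\{\bar\Gamma h:\ h\in\bar N_S,\ hUh^{-1}\subset L_S\}.
\]
\end{subsec}

\begin{lemma}\label{lem:lin}
If $L\not\supset M_1$, then $\bar\mu(\mathcal{X}(L))=0$.
\end{lemma}

\begin{proof}
Let $L$ be a counterexample of minimal dimension. It is not normal, by the definition of $M_1$. Let $\mathcal{P}\subset V$ consist of one primitive vector on each of the lines spanned by $(\det\mathfrak{l})\gamma$, $\gamma\in\bar\Gamma$. No element of $\mathcal{P}$ is fixed by $N$, and $\bar\Gamma$ permutes $\mathcal{P}$ up to $S$-units. For $w\in\mathcal{P}$ and $h\in\bar N_S$ put
\[
F_w(h)=\|wh\|,\qquad F'_w(h)=\|wh_v\wedge\xi\|_v\prod_{v'\ne v}\|wh_{v'}\|_{v'} .
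\]
Then $\bar\Gamma h\in\mathcal{X}(L)$ if and only if some $F'_w(h)$ vanishes. If two of them vanish, then $\bar\Gamma h\in\mathcal{X}(L_1)$, where $L_1$ is the identity component of the intersection of two different conjugates of $L$. By minimality such points form a null set. So there are $R>0$ and a compact set $\mathcal{C}$ with $\bar\mu(\mathcal{C})>0$ such that at each point of $\mathcal{C}$ exactly one $w$ has $F'_w=0$, and this $w$ has $F_w<R$.

Fix $0<\epsilon<1$ and put $\Phi_w=\max(\epsilon F_w/R,\,F'_w/\delta)$. Only finitely many $w$ have $F_w\le 2R/\epsilon$ somewhere on a given compact subset of $\bar N_S$. Hence, for small $\delta>0$, there is an open set $\mathcal{E}\supset\mathcal{C}$ such that at each point of $\mathcal{E}$ one $w$ has $\Phi_w<\epsilon$ and all the others have $\Phi_w>1$.

Let $n$ be large. Replacing $c_n$ by the polynomials of Lemma~\ref{lem:growth}(ii) changes $F_w$ and $F'_w$ by $o(F_w)$, uniformly in $w$. It therefore changes $\Phi_w$ by a factor $1+o(1)$. So the functions $f_w=\Phi_w\circ\bar c_n$ are good on $B(0,3)$, with constants independent of $w,n,\epsilon,\delta$. By Lemma~\ref{lem:growth}(i), $\sup_Bf_w>1$ for all $w$.

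Let $J=\{s\in B:\bar\Gamma\bar c_n(s)\in\mathcal{E}\}$. For $s\in J$ take the $w$ with $f_w(s)<\epsilon$. There is $\rho=\rho(s)\le1$ such that $f_w\le1$ holds on $B(s,\rho)$ but not on $B(s,2\rho)$. By the choice of $\mathcal{E}$ we have $f_w<\epsilon$ on all of $J\cap B(s,\rho)$. Hence
\[
|J\cap B(s,\rho)|\le C_0\epsilon^\alpha|B(s,2\rho)|\ll\epsilon^\alpha|B(s,\rho/5)| .
\]
By Vitali's lemma, $J$ is covered by balls $B(s,\rho)$ for which the balls $B(s,\rho/5)$ are disjoint. So $|J|\ll\epsilon^\alpha$, and $\bar\mu(\mathcal{C})\le\liminf\bar\mu_n(\mathcal{E})\ll\epsilon^\alpha$. Letting $\epsilon\to0$ gives a contradiction.
\end{proof}

\begin{subsec}
\emph{End of the proof of Theorem~\ref{thm:equi}.}
There are countably many subgroups $L$. By Lemma~\ref{lem:lin} and measure classification, almost every $U$-ergodic component of $\bar\mu$ is invariant under a conjugate of a subgroup of finite index in some $L_S$ with $L\supset M_1$. The group $M_1(\Q_q)$ is normal in $\bar N_S$. It is generated by one-parameter unipotent subgroups, so it has no proper subgroup of finite index. Hence it preserves $\bar\mu$.

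Let $M_2\subset N$ be the preimage of $M_1$. An $M_S$-invariant probability measure on $\Gamma\backslash N_S$ is determined by its image in $\bar\Gamma\backslash\bar N_S$. So $M_2(\Q_q)$ preserves $\mu$. Lift $\mu$ to a left $\Gamma$-invariant measure on $N_S$. For the normal subgroups $M_2(\Q_q)$ and $(M_2)_S$, left and right invariance are equivalent, because conjugation preserves their Haar measures. So the lift is left invariant under the closure of $\Gamma M_2(\Q_q)$. This closure contains $(M_2)_S$, by strong approximation for $M_2$ away from $q$. Thus $(M_2)_S$ preserves $\mu$, which contradicts the maximality of $M$. \qed
\end{subsec}

\section{Orbits of simply connected groups}

\begin{theorem}\label{thm:orbit}
Let $G$ be a connected linear $\Q$-group and $X=H\backslash G$, with $H$ connected and base point $x_0$. Suppose that $N=G\scu$ acts transitively on $X$. Let $j\colon X\to Z$ be an equivariant morphism to a quasi-projective $G$-variety. Let $g_n\in N_S$ be such that $(x_0g_n)$ is escaping and wide, and $j(x_0g_n)\to y\in Z(\Q_S)$. Then for every open neighbourhood $\sW$ of $y$, the points $x\in x_0N(\Q)$ with $j(x)\in\sW$ are dense in $x_0N(\A^S)$.
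\end{theorem}

We shall build an expanding family whose image in $Z$ tends to a point of $\sW$.

\begin{subsec}
Let $V_1$ be a faithful representation of $G$. Choose a representation $V$ of $G$ which contains $\bigwedge V_1$, $\bigwedge\fg$ and $\Aff(G)$, and whose restriction to $N$ contains $\Aff(N)$. This is possible because $\Aff(N)$ is a representation of the normal subgroup $G\ssu$, and so embeds in a representation of $G$. Put $W=\bigwedge V$.

Let $H_N$ be the identity component of the stabilizer of $x_0$ in $N$, and let $A\subset H_N$ be a maximal split torus. By an \emph{eigenvector} we mean a rational vector $w$ in a representation of $G$ which spans an $H$-stable line and is not fixed by $N$. The torus $A$ acts on it through a character $\chi_w$. As $N$ has no characters, a tensor product of eigenvectors is an eigenvector.
\end{subsec}

\begin{lemma}\label{lem:eig}
If $w$ is an eigenvector with $\chi_w=0$, then $\|wg_n\|\to\infty$.
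\end{lemma}

\begin{proof}
The character of $H$ on $w$ is rational and trivial on $A$, hence trivial on $H_N$. So for some $m\ge1$ its $m$-th power is trivial on $H\cap G\ssu$, and extends to $G=HG\ssu$. After twisting by this extension, $w^{\otimes m}$ is fixed by $H$. Then $x_0g\mapsto w^{\otimes m}g$ is a test map.
\end{proof}

\begin{subsec}\label{ss:coord}
\emph{Coordinates at infinity.}
By Hironaka's theorem there is a smooth projective compactification $N^c$ of $N$, with strict normal crossings boundary, such that $g\mapsto j(x_0g)$ extends to a morphism $\pi$ from $N^c$ to a projective closure of $Z$. It need not be equivariant. Passing to a subsequence, we assume that $g_n\to\omega\in N^c(\Q_S)$. Then $\pi(\omega)=y$.

Near $\omega_v$ choose \'etale coordinates $(\tau,\sigma)$ defined over $\Q$, where $\tau=(\tau_i)_{i\in I_v}$ are equations of the boundary components through $\omega_v$. Let $w\ne0$ be a $\Q_v$-vector of a representation of $N$. On a polydisc around $\omega_v$ we have an expansion
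\[
wg=\sum_\alpha w_\alpha(\sigma)\,\tau^\alpha ,
\]
with exponents $\alpha\in\Z^{I_v}$ bounded below. For $a=(a_v)\in\prod_{v\in S}\R_{>0}^{I_v}$ put
\[
\nu_{v,a}(w)=\min\{\langle a_v,\alpha\rangle:w_\alpha\not\equiv0\},
\]
and for rational $w$ put $\nu_a(w)=\sum_v\nu_{v,a}(w)$.

Only the exponents which are minimal for the coordinatewise order matter, and they are finite in number. This has two consequences. First, with $a(n)_{v,i}=-\log|\tau_i(g_{n,v})|_v$,
\begin{equation}\label{eq:trop}
\log\|wg_{n,v}\|_v\le-\nu_{v,a(n)}(w)+O_w(1).
\end{equation}
Second, the vectors $w$ of a finite-dimensional space give only finitely many functions $a\mapsto\nu_{v,a}(w)$. Indeed, consider the minimal elements among all exponents occurring in that space. The vectors in which all of them occur give one function. The other vectors lie in finitely many proper subspaces, and we conclude by induction on the dimension.
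\end{subsec}

\begin{lemma}\label{lem:weights}
There exist an integral $a$ and a cocharacter $\lambda$ of $A$ such that:

{\rm (i)} $\langle\lambda,\chi_w\rangle+\nu_a(w)<0$ for every eigenvector $w\in W$;

{\rm (ii)} $\sum_{v,i}\nu_{v,a}(e_{v,i})<0$ for every free quotient $Q$ and all bases $(e_{v,i})_i$ of $\fq\otimes\Q_v$, $v\in S$.
\end{lemma}

\begin{proof}
The eigenvectors of $W$ give finitely many pairs $(\chi_w,\ a\mapsto\nu_a(w))$. Let $w_1,\dots,w_r$ represent them. The cone
\[
\Bigl\{m\in\R_{\ge0}^r:\ \sum m_i\chi_{w_i}=0\Bigr\}
\]
is generated by finitely many nonzero integral vectors. For such a generator $m$, Lemma~\ref{lem:eig} applied to $\bigotimes w_i^{\otimes m_i}$ gives $\prod\|w_ig_n\|^{m_i}\to\infty$. By \eqref{eq:trop}, the inequality
\begin{equation}\label{eq:cone}
\sum m_i\nu_a(w_i)<0
\end{equation}
holds for $a=a(n)$ with $n$ large. Condition (ii) also amounts to finitely many inequalities in $a$. They hold for $a=a(n)$ with $n$ large, by \eqref{eq:trop} and wideness.

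All these inequalities are strict, continuous and homogeneous in $a$, so they have a common integral solution $a$. By Farkas' lemma, \eqref{eq:cone} for all generators implies that the system $\langle\lambda,\chi_{w_i}\rangle+\nu_a(w_i)<0$ has a rational solution $\lambda$. Multiply $a$ and $\lambda$ by a common denominator.
\end{proof}

\begin{construction}\label{con}
Choose $\sigma^0_v$ with coordinates in $E_v$ and close to $\sigma(\omega_v)$, so that the points $\omega'_v$ with coordinates $(0,\sigma_v^0)$ satisfy $\pi(\omega')\in\sW$. For $v\in S$ let $g_v(b,t)$ be the point of $N$ with coordinates
\[
\tau_i=t^{a_{v,i}}(1+b_i)\quad(i\in I_v),\qquad\sigma_l=\sigma^0_{v,l}+b_l\quad(l\notin I_v).
\]
This defines a family, since the $\omega'_v$ are algebraic points. We have $g(b,t)\to\omega'$ as $(b,t)\to0$. Distinct monomials in the $1+b_i$ are linearly independent over the functions of $\sigma$, so $\mathrm{ord}_t(wg_v)=\nu_{v,a}(w)$.

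We now use the stabilizer. Choose a prime $q\notin S$ such that the semisimple quotients of $N$ and $H\ssu$ split over $E_q$. Let $\xi_1,\xi_2,\dots$ be a basis of $\fh\ssu\otimes E_q\subset\fn\otimes E_q$ consisting of nilpotent elements. Put
\[
g^\flat_\infty=\lambda(t)g_\infty,\qquad
g^\flat_v=g_v\quad(v\in S\smallsetminus\{\infty\}),\qquad
g^\flat_q=\prod_i\exp(b_i\xi_i/t).
\]
Let $h=h(b')$, in new variables $b'$, be the local inverse of an \'etale chart of $H$ at $1$ defined over $\Q$. Define a family in $N$ for the set $S\cup\{q\}$ by
\[
g^*_v=h^{-1}g^\flat_v\,h .
\]
Then
\begin{equation}\label{eq:image}
x_0g_v^*=x_0g_vh\quad(v\in S),\qquad x_0g^*_q=x_0 .
\end{equation}

From now on $\nu$, $F_v^i$ and $\deg$ refer to $g^*$. Every neighbourhood of $1$ in $H(\Q_v)$ is Zariski dense. So $F^i_v$ is the largest $H$-stable subspace on which $\mathrm{ord}_t(wg_v^\flat)\ge i$. In particular $\deg$ is invariant under $H(\Q)$. By Lemma~\ref{lem:weights}(i),
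\begin{equation}\label{eq:neg}
\nu(w)=\langle\lambda,\chi_w\rangle+\nu_a(w)<0\qquad\text{for every eigenvector }w\in W .
\end{equation}
\end{construction}

\begin{proposition}\label{prop:key}
The family $g^*$ is expanding on $V$.
\end{proposition}

\begin{proof}
By \eqref{eq:super} the subspaces of $V$ of maximal degree are closed under sums. Let $V'$ be the largest one. It is stable under $H(\Q)$, hence under $H$, and $\deg V'\ge0$. By \eqref{eq:det} and \eqref{eq:neg}, $\det V'$ is fixed by $N$. So $V'$ is stable under $G$. By Lemma~\ref{lem:log}, $\deg_vV'=0$ for all $v$. In particular every subspace of degree $\ge0$ lies in $V'$. It remains to prove that $N$ acts trivially on $V'$.

Let $M$ be the identity component of the kernel of this action, and suppose that $M\ne N$. The group $M$ is normalized by $G$. By Lemma~\ref{lem:log} every $g_v^*$ is logarithmic modulo $\fm$. We use this in three ways.

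First, at $b=b'=0$ we have $(g^*_q)^{-1}\partial g^*_q/\partial b_i=\xi_i/t$. Hence $\fh\ssu\subset\fm$.

Second, the derivatives with respect to $b'$ at $b'=0$ show that $\zeta-\zeta g_v^\flat$ has no pole modulo $\fm$, for all $\zeta\in\fh$ and all $v$. So the vector $\det(\fh+\fm)\in W$, which spans an $H$-stable line, has $\nu\ge0$. By \eqref{eq:neg} it is fixed by $N$. Thus $HM$ is normal in $G$, and the image of $H_N$ in $N/M$ is normal. This image is a torus, because $\fh\ssu\subset\fm$. A simply connected group has no nontrivial normal torus, so $N/M\to G/HM$ is an isogeny. Consequently there is a surjection $\theta\colon G\to Q$, trivial on $H$ and on $M$, where $Q$ is either $\Ga$ or $\Q$-simple adjoint.

Third, $\theta(g_q^*)=1$, and for $v\in S$ the family $\theta(g^*_v)=\theta(g_v)$ is logarithmic. If $Q$ is simple, it is a free quotient. Lemma~\ref{lem:log} then gives $\deg\fq=0$, contrary to Lemma~\ref{lem:weights}(ii). If $Q=\Ga$, then $\theta\in\Aff(G)\subset W$ is an eigenvector. By \eqref{eq:neg} some $\theta(g_v)$ has a pole. So does $t\,\partial\theta(g_v)/\partial t$, which is again a contradiction.
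\end{proof}

\begin{subsec}
\emph{Proof of Theorem~\ref{thm:orbit}.}
Let $u^S\in N(\A^S)$. By Proposition~\ref{prop:key}, Theorem~\ref{thm:equi} applies to $g^*$ and $S\cup\{q\}$. It gives parameters $(b,b',t)$ arbitrarily close to $0$, and $u'\in N(\A)$ arbitrarily close to $(u^S,1)\in N(\A^S)\times N_S$, such that
\[
\gamma=g^*(b,b',t)\,u'\in N(\Q).
\]
By \eqref{eq:image}, away from $S$ the point $x_0\gamma$ equals $x_0u'$, which is close to $x_0u^S$. At $S$ we have $j(x_0\gamma)=\pi(g(b,t))\,h(b')\,u'_S$, which is close to $\pi(\omega')\in\sW$. \qed
\end{subsec}

\section{Proof of the main theorem}

We return to an arbitrary number field $k$. Let $\Sigma$ be the set of places of $\Q$ below $S$.

\begin{subsec}
\emph{Reduction to one adelic orbit.}
Choose an open neighbourhood $\mathcal{K}$ of $1$ in $G(\A)$ with $x\mathcal{K}\subset\sU$ and $y\mathcal{K}\subset\sW$. The set $x\mathcal{K}$ is open because $H$ is connected. Apply \eqref{eq:BD} to a larger set of places, away from which $G^{\rm sc}$ has strong approximation. It shows that $x\mathcal{K}$ meets $X(k)N(\A)G(k_\infty)^0$.

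The group $N\rtimes C$ acts transitively on $X$, and $N(k_\infty)$ is connected. So the connected components of $X(k_\infty)$ are the orbits of $N(k_\infty)C(k_\infty)^0$. We obtain $\kappa\in\mathcal{K}$, $c\in C(k_\infty)^0$ and $x_0\in X(k)$ with
\[
x\kappa c^{-1}\in x_0N(\A).
\]
Replace $x,y,\sU,\sW$ by $x\kappa c^{-1}$, $y\kappa c^{-1}$, $\sU c^{-1}$, $\sW c^{-1}$, and conjugate $g_n$ by $\kappa c^{-1}$. The new sequence $(xg_n)$ is a fixed translate of the old one, so it is escaping and wide. We may thus assume that $x\in x_0N(\A)$, and it suffices to find $x'\in X(k)\cap\sU N(k_S)$ with $j(x')\in\sW$. We take $x_0$ as base point.
\end{subsec}

\begin{subsec}
\emph{The fibre.}
Let $X_0=x_0N$. It is a homogeneous space of the connected group $HG\ssu$. The largest anti-affine subgroup $H_{\rm ant}$ of $H$ is central in $G$. So it acts trivially on $X$, and on the closure of $j(X)$, by which we replace $Z$. The group $G_0=HG\ssu/H_{\rm ant}$ is linear, and acts on $X_0$ with connected stabilizer. Moreover $G_0\scu$ is a quotient of $N$ by a unipotent group, so it has the same orbits as $N$ on rational, local and adelic points.

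Pass to Weil restrictions. A test map $X_0\to V$ for $G_0$ extends to a test map $X\to V\times^{HG\ssu}G$. A free quotient of $G_0$ extends to a free quotient of $G$. So $(xg_n)$ is escaping and wide in $X_0$.

Let $X_0^c$ be an equivariant projective compactification of $X_0$ over $k$, which exists by Chevalley's theorem. Along a subsequence, the image of $xg_n$ in $Z\times X_0^c$ converges at all places above $\Sigma$. At such a place $v\notin S$ the limit is $(j(x_v),x_v)$. Apply Theorem~\ref{thm:orbit} to the Weil restriction of $X_0\to Z\times X_0^c$ and the set $\Sigma$. We get $x'\in x_0N(k)$ which satisfies $j(x')\in\sW$ and is arbitrarily close to $x$ in $X(\A^S)$. Since also $x'\in x_SN(k_S)$ at $S$, we have $x'\in\sU N(k_S)$. This proves Main Theorem~\ref{thm:main}. \qed
\end{subsec}

\begin{subsec}
\emph{Proof of Proposition~\ref{prop:BD}.}
For $p\in\Sigma$ let $\fn_p^+$ be the $\Q_p$-span of the nilpotent elements of $\bigoplus_{v\in S,\,v|p}\fn\otimes_kk_v$. It is stable under $G$. Choose a basis of nilpotent elements $\xi_1,\dots,\xi_r$. Choose polynomials $f_i$ with $f_i(l)=\delta_{il}$ for $0\le l\le r$. Put $u_p(s)=\prod_i\exp(f_i(s)\xi_i)$ and $g_n=(u_p(s_{n,p}))_p$, where $|s_{n,p}|_p\to\infty$.

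Let $w\ne0$ be a $\Q_p$-vector in a representation of $R_{k/\Q}N$. Then $wu_p(s)$ is a nonzero polynomial, and it is constant only if $\fn_p^+$ kills $w$.

Each $k$-simple factor of $G^{\rm sc}$ is isotropic at some place of $S$ \cite[Theorem 7.12]{PR}. So every free quotient receives some $\fn_p^+$ nontrivially, and $(xg_n)$ is wide. For the same reason, no proper ideal of the $\Q$-Lie algebra $\fn$ contains all the $\fn_p^+$ after extension of scalars. Now let $\varphi$ be a test map. If each $\fn_p^+$ killed $\varphi(x_p)$, then by equivariance it would kill all values of $\varphi$. The annihilator of these values is an ideal defined over $\Q$, so it would be $\fn$. This is impossible for a test map. Hence $(xg_n)$ is escaping. \qed
\end{subsec}

\section{The Runge obstruction}

In this section $G$ is linear. Our proof of Theorem~\ref{thm:iff} applies to any equivariant morphism $j\colon X\to Z$ with $Z$ quasi-projective.

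\begin{subsec}\label{ss:iff}
\emph{Proof of Theorem~\ref{thm:iff}.}
(a)$\Rightarrow$(b). We may assume that $k=\Q$. Let $(x_n)$ be a generic sequence tending to $z$, and let $\varphi\colon X\to V$ be a test map. The map $[\varphi]\colon X\to\mathbb{P}(V)$ is not constant, since $X$ has only constant invertible functions. By Northcott's theorem and genericity, the height $\prod_v\|\varphi(x_n)\|_v$, taken over all places, tends to infinity. The product over $v\notin S$ is bounded above, because $(x_n)$ converges in $X(\A^S)$. So $(x_n)$ is escaping.

(b)$\Rightarrow$(a). Let $(z_n)$ be an escaping sequence in $X(\A)^{\Br}$ tending to $z=(x^S,y)$. It is wide, as there is no free quotient. The group $N$ is transitive on $X$, so $N(k_S)$ has finitely many orbits in $X(k_S)$ \cite[\S6.4]{PR}. We may therefore assume that $z_{n,S}=x_Sg_n$ with $g_n\in N(k_S)$. The set $X(\A)^{\Br_1(X,G)}$ is closed, and it is stable under $N(\A)$ by \cite[Corollary 3.6]{BD}. So it contains $x=(x^S,x_S)$. At any finite set of places, $xg_n$ and $z_n$ differ by a bounded sequence in $G$. Thus $(xg_n)$ is escaping and wide.

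Main Theorem~\ref{thm:main} with $C=1$ gives rational points arbitrarily close to $z$. They can be chosen outside a given proper closed subset $F\subset R_{k/\Q}X$. To see this, fix a prime $p\notin\Sigma$, move $x$ off $F$ by a small element of $N(k\otimes\Q_p)$, and shrink $\sU$. There are countably many $F$, so a diagonal argument yields a generic sequence. \qed
\end{subsec}

\begin{subsec}
\emph{Proof of Theorem~\ref{thm:div}.}
Suppose that rational points $x_n$ tend to $z$. Then $z$ lies in the closure of $X(\A)^{\Br}$. For $f\in\Q[Z]$ the sequence $f(x_n)$ converges in $\A$, so it is eventually constant. If $(x_n)$ is generic, this forces $f$ to be constant.

Conversely, suppose that $\Q[Z]=\Q$. For $f\in\bar\Q[X]^*$, either $f$ or $f^{-1}$ is regular along $D$, so $f$ is constant. A nonconstant equivariant map $\varphi$ from $X$ to a representation, defined over $\Q_v$, has a pole along $D$. The zero locus of its leading term is $G$-stable, hence empty. So $\|\varphi\|_v\to\infty$ along any sequence tending to a point of $D(\Q_v)$. Apply this to the test maps and to the maps $x\mapsto e\,\theta(x)$ of \ref{ss:esc}. It follows that every sequence in $X(\A)$ tending to $z$ is escaping and wide. Now argue as in \ref{ss:iff}, with $S=\{v,\infty\}$. \qed
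\end{subsec}

\begin{corollary}\label{cor:disc}
Let $X=H\backslash G$ with $H$ arbitrary, and suppose that $H^0\backslash G$ satisfies the assumptions of Theorem~\ref{thm:iff}. Let $Z\supset X$ and $S$ be as there. Let $X^\sigma\to X$ be the twists of the $(H/H^0)$-torsor $H^0\backslash G\to X$. A point $z\in X(\A^S)\times Z(k_S)$ is the limit of a generic sequence in $X(k)$ if and only if, for some $\sigma$, it is the limit of the image of an escaping sequence in $X^\sigma(\A)^{\Br}$.
\end{corollary}

\begin{proof}
Each $X^\sigma$ is a homogeneous space of $G$ with connected geometric stabilizers. If $X^\sigma(\A)^{\Br}\ne\emptyset$, it has a rational point \cite{B}, and then it satisfies the assumptions of Theorem~\ref{thm:iff}. By the Chevalley--Weil theorem, a sequence in $X(k)$ which converges in $X(\A^S)$ has a subsequence lifting to a single $X^\sigma(k)$. The map $X^\sigma(\A^S)\to X(\A^S)$ is proper, so lifts converge away from $S$ along a subsequence. Finally, a sequence in $X^\sigma(k)$ is generic if and only if its image is. It remains to apply \ref{ss:iff} to $X^\sigma\to Z$.
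\end{proof}

\end{document}
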